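\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\rn{\mathbb R^n}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\MM{\mathcal M}
\def\ve{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\CP}{Cap}

\numberwithin{equation}{section}

\begin{document}

\title[Higher-order capacitary inequalities]
{Higher-order capacitary inequalities on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maz'ya's capacitary strong type inequality holds on every open set for
first-order derivatives, and on $\rn$ for derivatives of any order. We
settle the problem of its validity on arbitrary open sets for
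derivatives of order $m\ge2$ in $L^p$, $1<p<\infty$. It holds on all of
them if and only if $p>n$. When $mp>n$, it holds on a prescribed bounded
open set if and only if that set supports the Hardy inequality of order
$m$. We also find the exact range of parameters for the inequality
restricted to nonnegative functions, for its weak type version, and for
the decomposition of functions in $W^{m,p}_0(\Omega)$ into differences
of nonnegative ones. These ranges depend on the parity of $m$.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

Let $\Omega$ be a bounded open set in $\rn$, $n\ge2$, let $m\in\N$, and
let $1<p<\infty$. The capacity of a compact set $F\subset\Omega$ is
\[
\cp(F,\Omega)=\inf\Big\{\int_\Omega|\nabla^mv|^p\,dx:\
v\in C_c^\infty(\Omega),\ v\ge1\text{ on }F\Big\}.
\]
A classical theorem of Maz'ya \cite{Ma73} asserts that, if $m=1$, then
\begin{equation}\label{strong}
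\int_0^\infty\cp(\{|u|\ge t\},\Omega)\,d(t^p)
\le C\int_\Omega|\nabla^mu|^p\,dx
\quad\text{for }u\in C_c^\infty(\Omega),
\end{equation}
with no assumption on $\Omega$. The main use of \eqref{strong} is to turn
inequalities for sets into inequalities for functions. It shows that
every Borel measure $\mu$ on $\Omega$ satisfying the isocapacitary
condition
\begin{equation}\label{isocap}
\mu(F)\le\cp(F,\Omega)\quad\text{for every compact }F\subset\Omega
\end{equation}
also satisfies the trace inequality
\begin{equation}\label{trace}
\int_\Omega|u|^p\,d\mu\le C\int_\Omega|\nabla^mu|^p\,dx
\quad\text{for }u\in C_c^\infty(\Omega).
\end{equation}
Up to a constant factor, \eqref{isocap} is obviously necessary for
\eqref{trace}.

The proof for $m=1$ rests on truncation, which does not preserve
higher-order Sobolev spaces. Maz'ya \cite{Ma73} overcame this difficulty
for $m=2$ and nonnegative $u$. On the whole of $\rn$, the inequality was
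proved for every $m$ by Adams \cite{Ad}, and extended to fractional
orders and general kernels by Dahlberg \cite{Da} and Hansson \cite{Han}.
Accounts can be found in \cite[Chapter~7]{AH} and
\cite[Chapter~11]{Mabook}. The arguments on $\rn$ replace $u$ with a
positive potential, and so destroy zero boundary values. Whether
\eqref{strong} survives for higher derivatives on an arbitrary open set
is a question of Maz'ya; see \cite[Chapter~11]{Mabook} and the problem
list \cite{Ma18}. To the best of our knowledge, it has remained open.

Our first result gives the answer for all $m$, $n$ and $p\in(1,\infty)$.
From now on, $\Omega$ always denotes a nonempty bounded open subset of
$\rn$.

\begin{theorem}\label{T:all}
Let $m,n\ge2$ and $1<p<\infty$. If $p>n$, then \eqref{strong} holds for
every $\Omega$, with $C=C(m,n,p)$. If $p\le n$, then there is a bounded
domain on which \eqref{strong} fails for every constant $C$.
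\end{theorem}

The same examples show that the isocapacitary criterion itself breaks
down.

\begin{corollary}\label{C:trace}
Let $m,n\ge2$ and $1<p<\infty$. If $p>n$, then \eqref{isocap} implies
\eqref{trace} for every $\Omega$ and $\mu$. If $p\le n$, then there are a
bounded domain and a measure on it satisfying \eqref{isocap} for which
\eqref{trace} fails for every constant $C$.
\end{corollary}

We next consider a prescribed open set. Put $d(x)=\dist(x,\partial\Omega)$.
The relevant property of $\Omega$ is the Hardy inequality
\begin{equation}\label{hardy}
\int_\Omega\frac{|u|^p}{d^{mp}}\,dx\le C\int_\Omega|\nabla^mu|^p\,dx
\quad\text{for }u\in C_c^\infty(\Omega).
\end{equation}
It is known to hold when $\rn\setminus\Omega$ is uniformly $p$-fat
\cite{Le,Wa90}, and hence on Lipschitz domains and on simply connected
planar domains. Our upper bounds apply to the larger capacity
$\CP(F,\Omega)$, in whose definition the test functions
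$v\in C_c^\infty(\Omega)$ must satisfy $0\le v\le1$, and $v=1$ in a
neighborhood of $F$.

\begin{theorem}\label{T:given}
Let $m,n\ge2$ and $1<p<\infty$. There is a constant $C=C(m,n,p)$ such
that
\begin{equation}\label{withhardy}
\int_0^\infty\CP(\{|u|\ge t\},\Omega)\,d(t^p)
\le C\int_\Omega\Big(|\nabla^mu|^p+\frac{|u|^p}{d^{mp}}\Big)dx
\end{equation}
for every $\Omega$ and every $u\in C_c^\infty(\Omega)$. In particular,
\eqref{hardy} implies \eqref{strong}.

Conversely, if $mp>n$, then the following properties of $\Omega$ are
equivalent:
\begin{itemize}
\item[(i)] the Hardy inequality \eqref{hardy} holds;
\item[(ii)] the capacitary inequality \eqref{strong} holds;
\item[(iii)] inequality \eqref{trace} holds, with one constant, for all
measures satisfying \eqref{isocap}.
\end{itemize}
\end{theorem}

\begin{remark}\label{R:sharp}
The assumption $mp>n$ cannot be relaxed. Whenever $mp\le n$, there is a
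bounded domain on which \eqref{strong} holds and \eqref{hardy} fails; see
the end of Section~\ref{S:proofs}. In that range we do not characterize
the individual sets that support \eqref{strong}.
\end{remark}

Since Maz'ya's second-order theorem concerns nonnegative functions, one
may hope that a sign condition restores \eqref{strong} for every $m$. It
does so only in part.

\begin{theorem}\label{T:positive}
Let $m,n\ge2$ and $1<p<\infty$. Inequality \eqref{strong}, restricted to
nonnegative functions, holds on every $\Omega$ if and only if one of the
following conditions is satisfied:
\begin{equation}\label{rangepos}
\begin{cases}
m=2,\\
m\ge3\text{ is odd and }p>n,\\
m\ge4\text{ is even and }p>\frac n2.
\end{cases}
\end{equation}
In these cases one can take $C=C(m,n,p)$ and replace $\cp$ with $\CP$.
\end{theorem}

\begin{remark}
Capacities decrease when $\Omega$ grows. Therefore the positive parts of
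Theorems \ref{T:all} and \ref{T:positive} extend to unbounded open sets.
For the same reason, in the remaining cases no single constant works for
all bounded open sets with smooth boundary.
\end{remark}

For functions that change sign, even the weak type inequality
\begin{equation}\label{weak}
\sup_{t>0}\,t^p\cp(\{|u|\ge t\},\Omega)\le C\int_\Omega|\nabla^mu|^p\,dx
\quad\text{for }u\in C_c^\infty(\Omega)
\end{equation}
is not evident. It is tied to another old question: is every function in
$W^{m,p}_0(\Omega)$ a difference of two nonnegative functions from the
same space? Ancona \cite{An} obtained such decompositions by means of
Hardy inequalities, an approach which covers Lipschitz domains and the
range $p>n$. The question was pursued by Wannebo \cite{Wa04}. As far as we
know, the study of Hardy inequalities restricted to nonnegative
functions, and the suggestion that the parity of $m$ should matter, go
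back to his work. The next theorem answers the question. Even and odd
orders play roles opposite to those in \eqref{rangepos}.

\begin{theorem}\label{T:cone}
Let $m,n\ge2$ and $1<p<\infty$. The following statements are equivalent.
\begin{itemize}
\item[(i)] Either $m$ is even and $p>n$, or $m$ is odd and $p>\frac n2$.
\item[(ii)] There is a constant $C=C(m,n,p)$ such that, for every
$\Omega$ and every $u\in C_c^\infty(\Omega)$, some
$v\in C_c^\infty(\Omega)$ satisfies $v\ge|u|$ and
$\|\nabla^mv\|_p\le C\|\nabla^mu\|_p$.
\item[(iii)] For every $\Omega$, each function in $W^{m,p}_0(\Omega)$ is a
difference of two nonnegative functions in $W^{m,p}_0(\Omega)$.
\item[(iv)] For every $\Omega$ there is a constant $C$ such that
\[
\cp(F_1\cup F_2,\Omega)\le C\big(\cp(F_1,\Omega)+\cp(F_2,\Omega)\big)
\]
for all compact sets $F_1,F_2\subset\Omega$.
\item[(v)] For every $\Omega$ there is a constant $C$ such that
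\eqref{weak} holds.
\end{itemize}
\end{theorem}

The choice $p=2$ corresponds to the Dirichlet problem for the
polyharmonic operator. In this case Theorems \ref{T:all},
\ref{T:positive} and \ref{T:cone} read as follows.

\begin{corollary}
Let $m,n\ge2$ and $p=2$. Then \eqref{strong} fails on some bounded
domain. It holds for nonnegative functions on every $\Omega$ if and only
if either $m=2$, or $m$ is even and $n\le3$. The nonnegative functions
span $W^{m,2}_0(\Omega)$ for every $\Omega$ if and only if $m$ is odd and
$n\le3$.
\end{corollary}

Our upper bounds use a type of estimate found in the work of Cianchi, Pick and Slav\'ikov\'a
\cite{CPS} on Sobolev spaces that are Banach algebras. They treat the two
kinds of terms in the Leibniz formula separately. The intermediate terms
are controlled through pointwise bounds by fractional powers whose
exponents add up to one, and they stay bounded at the critical exponent.
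The two extreme terms need a strictly stronger assumption
\cite[Lemma~3.1, Theorem~1.11 and Remark~3.4]{CPS}. Necessity is proved
on model domains, where the problem becomes one-dimensional.

A similar separation appears in our proofs. For \eqref{withhardy}, we
construct a compactly supported majorant of $|u|$ that obeys pointwise
bounds of the same form. The only cost is the extreme term
$u\nabla^m\eta$ produced by cut-off functions $\eta$, and this is the
Hardy term. For Riesz potentials such bounds are due to Hedberg
\cite{He}, and smooth truncation is the method of \cite{Ma73,Ad}. For the
counterexamples, we work at a critical exponent and multiply a logarithmic
function by a polynomial of degree less than $m$. The unbounded extreme
term then vanishes identically, and the values of the product are
described by a discrete Hardy operator. Two further tools are needed: an
absorption argument over many scales for the converse in
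Theorem~\ref{T:given}, and a substitute for the absolute value in spaces
of homogeneous polynomials for Theorem~\ref{T:cone}.

\section{Background}\label{S:background}

Functions in $C_c^\infty(\Omega)$ are extended by zero to $\rn$, and
$W^{m,p}_0(\Omega)$ is their closure in $W^{m,p}(\rn)$. Since $\Omega$ is
bounded, $\|\nabla^mu\|_p$ is an equivalent norm on this space. Here
$\|\cdot\|_p$ is the norm of $L^p(\rn)$. Unless otherwise stated, $c$ and
$C$ denote positive constants that depend only on $m$, $n$, $p$ and on
auxiliary exponents fixed in terms of them. We write $a\approx b$ if
$ca\le b\le Ca$.

Let $M$ be the Hardy--Littlewood maximal operator. Given $r\in(1,p)$, set
$\MM u=(M|\nabla^mu|^r)^{1/r}$. The maximal theorem gives
\begin{equation}\label{maximal}
\|\MM u\|_p\le C\|\nabla^mu\|_p .
\end{equation}

Let $u\in C^\infty(\rn)$, and let $B$ be a ball of radius $R$. Denote by
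$\Pi_Bu$ the Taylor polynomial of $u$ of degree $m-1$, averaged over $B$
against a fixed bump function rescaled to $B$. It depends continuously on
the center of $B$. Sobolev's integral representation
\cite[Chapter~4]{BS} yields
\begin{equation}\label{sobolev}
|\nabla^i(u-\Pi_Bu)(x)|\le C\int_B|x-y|^{m-i-n}|\nabla^mu(y)|\,dy
\end{equation}
for $x\in\overline B$ and $0\le i\le m-1$. If $(m-i)r>n$, then H\"older's
inequality gives
\begin{equation}\label{morrey}
\sup_{\overline B}|\nabla^i(u-\Pi_Bu)|
\le CR^{m-i}\Big(\frac1{|B|}\int_B|\nabla^mu|^r\,dy\Big)^{1/r}.
\end{equation}
On a cube $Q$ of side $\ell$ we have the standard interpolation
inequality
\begin{equation}\label{interp}
\ell^{i-m}\|\nabla^iu\|_{L^p(Q)}
\le C\big(\|\nabla^mu\|_{L^p(Q)}+\ell^{-m}\|u\|_{L^p(Q)}\big),
\qquad 0\le i\le m.
\end{equation}

For $0<s<n$, let $I_sh(x)=\int_{\rn}|x-y|^{s-n}h(y)\,dy$. If $m<n$ and
$u,h\in C_c^\infty(\rn)$, then
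\begin{equation}\label{riesz}
|u|\le CI_m|\nabla^mu|\qquad\text{and}\qquad
\|\nabla^mI_mh\|_p\le C\|h\|_p .
\end{equation}
The second estimate follows from the boundedness of the Riesz transforms.
See \cite{AH,St}.

We shall use the Whitney decomposition of $\Omega$
\cite[Chapter~VI]{St}. It consists of closed cubes $Q$ with disjoint
interiors and sides $\ell_Q$. The concentric cubes $Q^*=\frac65Q$ lie in
$\Omega$, each meets a bounded number of the others, and
$d\approx\ell_Q$ on $Q^*$. There are smooth functions
$\eta_Q,\zeta_Q$ with values in $[0,1]$ and supports in $Q^*$ such that
$\sum_Q\eta_Q=1$ in $\Omega$, $\zeta_Q=1$ on the support of $\eta_Q$, and
\[
|\nabla^i\eta_Q|+|\nabla^i\zeta_Q|\le C\ell_Q^{-i},\qquad 0\le i\le m.
\]

Finally, we recall the Krein--\v Smulian theorem on cones
\cite[Chapter~2]{AT}. If $X_+$ is a closed convex cone in a Banach space
$X$ and $X=X_+-X_+$, then there is a constant $C_X$ such that every
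$u\in X$ can be written as $u_1-u_2$, with $u_1,u_2\in X_+$ and
$\|u_1\|+\|u_2\|\le C_X\|u\|$.

\section{Key pointwise inequalities}\label{S:key}

Throughout this section, $m,n\ge2$ and $1<p<\infty$. The first two lemmas
deal with nonnegative functions $V\in C_c^\infty(\Omega)$ and
$G\in L^p(\Omega)$ such that
\begin{equation}\label{pointwise}
|\nabla^iV|\le G^{\frac im}\,V^{1-\frac im}
\quad\text{on }\{V>0\},\qquad 1\le i\le m .
\end{equation}
This is our counterpart of the estimate in \cite[Lemma~3.1]{CPS}.

\begin{lemma}\label{L:truncation}
If \eqref{pointwise} holds, then
\[
\int_0^\infty\CP(\{V\ge t\},\Omega)\,d(t^p)\le C\int_\Omega G^p\,dx .
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\Theta:\R\to[0,1]$ that vanishes on
$(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. For $l\in\Z$,
the function $v_l=\Theta(2^{-l}V)$ is admissible for
$\CP(\{V\ge2^l\},\Omega)$. Its derivatives vanish outside
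$E_l=\{2^{l-2}<V<2^{l-1}\}$. On $E_l$, the chain rule and
\eqref{pointwise} give
\[
|\nabla^mv_l|\le C\sum_{h=1}^m2^{-lh}
\sum_{\substack{i_1+\dots+i_h=m\\ i_1,\dots,i_h\ge1}}
|\nabla^{i_1}V|\cdots|\nabla^{i_h}V|
\le C\sum_{h=1}^m2^{-lh}GV^{h-1}\le C2^{-l}G .
\]
The sets $E_l$ are disjoint, so
$\sum_l2^{lp}\CP(\{V\ge2^l\},\Omega)\le C\int_\Omega G^p\,dx$. The claim
follows by the monotonicity of the capacity.
\end{proof}

\begin{lemma}\label{L:majorant}
For every $u\in C_c^\infty(\Omega)$ there are $V$ and $G$ satisfying
\eqref{pointwise} such that $V\ge|u|$ and
\[
\int_\Omega G^p\,dx\le
C\int_\Omega\Big(|\nabla^mu|^p+\frac{|u|^p}{d^{mp}}\Big)dx .
\]
\end{lemma}

\begin{proof}
Set $u_Q=\eta_Qu$. We consider only the finitely many Whitney cubes for
which $u_Q\not\equiv0$. By the Leibniz formula and \eqref{interp},
\begin{equation}\label{localize}
\sum_Q\|\nabla^mu_Q\|_p^p\le
C\int_\Omega\Big(|\nabla^mu|^p+\frac{|u|^p}{d^{mp}}\Big)dx .
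\end{equation}
We claim that there are a smooth positive function $U_Q\ge|u_Q|$ and a
function $G_Q$ such that $\|G_Q\|_{L^p(Q^*)}\le C\|\nabla^mu_Q\|_p$ and,
on $Q^*$,
\begin{equation}\label{local}
\ell_Q^{-m}U_Q\le CG_Q,\qquad
|\nabla^iU_Q|\le CG_Q^{\frac im}U_Q^{1-\frac im},\quad 0\le i\le m .
\end{equation}

If $m\ge n$, then $mp>n$. We take the constants $U_Q=\max|u_Q|$ and
$G_Q=\ell_Q^{-m}U_Q$, and use the Sobolev inequality
$\max|u_Q|\le C\ell_Q^{m-n/p}\|\nabla^mu_Q\|_p$.

If $m<n$, let $h=\zeta_Q(|\nabla^mu_Q|^2+\ve)^{1/2}$, with $\ve>0$ so small
that $\|h\|_p\le2\|\nabla^mu_Q\|_p$. Put $U_Q=CI_mh$, with $C$ as in the
first estimate of \eqref{riesz}, and $G_Q=Mh+|\nabla^mU_Q|$. Then
$U_Q\ge|u_Q|$, and the bound for the norm of $G_Q$ follows from
\eqref{riesz} and the maximal theorem. Since $h$ is supported in $Q^*$,
we have $I_mh\le C\ell_Q^mMh$ on $Q^*$. For $1\le i\le m-1$, splitting
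the integral at distance $\rho$ gives
\[
|\nabla^iI_mh|\le CI_{m-i}h\le C\big(\rho^{m-i}Mh+\rho^{-i}I_mh\big).
\]
The choice $\rho^m=I_mh/Mh$ proves \eqref{local} for these $i$. The cases
$i=0$ and $i=m$ are trivial, and the claim follows.

Now let $V_Q=\zeta_Q^mU_Q$. For $0\le a\le i\le m$, the first inequality
in \eqref{local} yields
\[
|\nabla^a(\zeta_Q^m)|\le C\ell_Q^{-a}\zeta_Q^{m-a}
\le C(G_Q/U_Q)^{\frac am}\zeta_Q^{m-i}\quad\text{on }Q^* .
\]
Hence, by the Leibniz formula and the second inequality in \eqref{local},
\[
|\nabla^iV_Q|\le C\zeta_Q^{m-i}G_Q^{\frac im}U_Q^{1-\frac im}
=CG_Q^{\frac im}V_Q^{1-\frac im}\quad\text{on }Q^* .
\]
By H\"older's inequality for sums, \eqref{pointwise} holds with
$V=\sum_QV_Q$ and $G=C\sum_QG_Q\chi_{Q^*}$. Moreover,
$V\ge\sum_Q|u_Q|=|u|$. The bound for $G$ follows from \eqref{localize}
and the bounded overlap of the cubes $Q^*$.
\end{proof}

The next lemma identifies the polynomials that can approximate a test
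function near a boundary point.

\begin{lemma}\label{L:boundary}
Let $1\le k\le m$, and let $r>1$ satisfy $(m-k+1)r>n$. Let
$u\in C_c^\infty(\Omega)$, $z\in\partial\Omega$ and $B=B(z,R)$. Then there
is a polynomial $P$, containing only monomials of degrees
$k,\dots,m-1$, such that
\[
\sup_{x\in\overline B}|u(x)-P(x-z)|
\le CR^m\Big(\frac1{|B|}\int_B|\nabla^mu|^r\,dy\Big)^{1/r}.
\]
Here $P=0$ if $k=m$.
\end{lemma}

\begin{proof}
Estimate \eqref{morrey} applies for $0\le i\le k-1$. Since $u$ vanishes
near $z$, it bounds $R^i|\nabla^i\Pi_Bu(z)|$ by the right-hand side above.
It thus suffices to delete the terms of degree less than $k$ from the
expansion of $\Pi_Bu$ at $z$.
\end{proof}

The first case of the following consequence is well known
\cite{Le,Wa90}. For the second, compare \cite{Wa04}. The use of the
maximal function follows \cite{Haj}.

\begin{lemma}\label{L:hardy}
Let $u\in C_c^\infty(\Omega)$. Assume either that $p>n$, or that $m$ is
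even, $p>\frac n2$ and $u\ge0$. Then $u$ satisfies the inequality in
\eqref{hardy} with $C=C(m,n,p)$.
\end{lemma}

\begin{proof}
Given $x\in\Omega$, choose $z\in\partial\Omega$ with $|x-z|=d(x)$, and let
$B=B(z,d(x))$. In the first case, fix $r\in(n,p)$.
Lemma~\ref{L:boundary} with $k=m$ gives $|u(x)|\le Cd(x)^m\MM u(x)$. In the
second case, fix $r\in(\frac n2,p)$ and take $k=m-1$. The polynomial $P$
is then odd, and hence
\[
0\le u(x)\le u(x)+u(2z-x)\le Cd(x)^m\MM u(x).
\]
In both cases we conclude by \eqref{maximal}.
\end{proof}

We end this section with an algebraic lemma. A homogeneous polynomial $H$
of degree $k$ on $\rn$ can be written uniquely as $H(y)=T[y,\dots,y]$,
where $T$ is a symmetric $k$-tensor. Let $\|H\|$ be the Euclidean norm of
$T$. It is invariant under orthogonal changes of coordinates. We write
$\partial_wH=w\cdot\nabla H$ for $w\in\rn$.

\begin{lemma}\label{L:modulus}
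Let $k\ge2$ be even. There are a map $H\mapsto H^\sharp$ of the space of
homogeneous polynomials of degree $k$ into itself, with $0^\sharp=0$, and
a constant $C=C(k,n)$, such that
\begin{itemize}
\item[(a)] $H^\sharp(y)\ge|H(y)|$ for every $y\in\rn$;
\item[(b)] $\|H_1^\sharp-H_2^\sharp\|\le C\|H_1-H_2\|$;
\item[(c)] $\|\partial_wH^\sharp\|\le C\|\partial_wH\|$ for every
$w\in\rn$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $k=2h$. Regard $T$ as the linear map $w\mapsto T[w,\cdot,\dots,\cdot]$
from $\rn$ into the space of $(k-1)$-tensors, and let $S=(T^*T)^{1/2}$.
Then
\[
|Sw|=|Tw|=\tfrac1k\|\partial_wH\|.
\]
Let $\xi_1,\dots,\xi_n$ be an orthonormal basis of eigenvectors of $S$,
with eigenvalues $s_1,\dots,s_n\ge0$. Let $A$ be the symmetric operator on
$(\rn)^{\otimes h}$ having $\xi_{i_1}\otimes\dots\otimes\xi_{i_h}$ as an
eigenvector with eigenvalue $\min\{s_{i_1},\dots,s_{i_h}\}$. With
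$y_i=y\cdot\xi_i$, define
\[
H^\sharp(y)=n^k\langle Ay^{\otimes h},y^{\otimes h}\rangle
=n^k\sum_{i_1,\dots,i_h}\min\{s_{i_1},\dots,s_{i_h}\}\,
y_{i_1}^2\cdots y_{i_h}^2 .
\]

By symmetry, $|T[\xi_{i_1},\dots,\xi_{i_k}]|\le|T\xi_{i_a}|=s_{i_a}$ for
every $a$. Choosing $a$ so that $|y_{i_a}|$ is largest, we see that each
of the $n^k$ terms in the expansion of $H(y)$ is at most
$\sum_is_iy_i^k$ in absolute value. This proves (a).

Every monomial of $H^\sharp$ that contains $y_i$ has a coefficient between
$0$ and $Cs_i$. Hence
$\|\partial_wH^\sharp\|\le C\sum_is_i|w\cdot\xi_i|\le C|Sw|$, which is (c).

To prove (b), we use Hilbert--Schmidt norms of operators. If $D$ and $D'$
are symmetric operators with orthonormal eigenbases $(f_i)$, $(f'_j)$ and
eigenvalues $(\lambda_i)$, $(\lambda'_j)$, then
\begin{equation}\label{HS}
\|D-D'\|^2=\sum_{i,j}(\lambda_i-\lambda'_j)^2\langle f_i,f'_j\rangle^2 .
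\end{equation}
In particular, $\|\,|D|-|D'|\,\|\le\|D-D'\|$. Let primes refer to a second
polynomial. The absolute value of
$\left(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\right)$ has $S$ as
its upper left block, so $\|S-S'\|\le\sqrt2\,\|T-T'\|$. This is the
inequality of Araki and Yamagami \cite{AY}. Next,
\[
\big(\min_as_{i_a}-\min_as'_{j_a}\big)^2\le\sum_{a=1}^h(s_{i_a}-s'_{j_a})^2
\qquad\text{and}\qquad\sum_{i,j}(\xi_i\cdot\xi'_j)^2=n.
\]
Applying \eqref{HS} first to $A,A'$ and then to $S,S'$, we obtain
\[
\|A-A'\|^2\le hn^{h-1}\|S-S'\|^2 .
\]
This shows that $A$ does not depend on the choice of the eigenbasis.
Since $H^\sharp$ depends linearly on $A$, it also proves (b).
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

We begin with the model domains on which all the counterexamples are
built. Let $k$ be an integer such that
\begin{equation}\label{critical}
0\le k\le m-1\qquad\text{and}\qquad\kappa:=(m-k)p\le n .
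\end{equation}
Since $\kappa>1$, we have $0\le n-\kappa<n-1$. Fix a compact set
$K\subset B(0,\frac12)\cap\{x_n=0\}$ and a probability measure $\nu$ on $K$
such that
\[
\nu(B(z,\rho))\approx\rho^{n-\kappa}\quad\text{for }z\in K,\ 0<\rho\le1 .
\]
If $\kappa=n$, take $K=\{0\}$. Otherwise, take a product of $n-1$
self-similar Cantor sets of dimension $\frac{n-\kappa}{n-1}$, with its
natural measure. Put $\delta(x)=\dist(x,K)$. A covering argument gives
\begin{equation}\label{regular}
\begin{aligned}
\nu(B(x,\rho))&\le C\rho^{n-\kappa}&&\text{for }x\in\rn,\ \rho>0,\\
|\{\delta\le\rho\}|&\approx\rho^\kappa&&\text{for }0<\rho\le1 .
\end{aligned}
\end{equation}
The set
\[
\Omega_k=B(0,2)\setminus K
\]
is a bounded domain. We write $e=(0,\dots,0,1)$.

For $j\ge1$, mollify the characteristic function of
$\{\delta\le\frac32\,2^{-j}\}$ at scale $2^{-j-2}$. The resulting function
$\psi_j\in C_c^\infty(B(0,2))$ takes values in $[0,1]$, equals $1$ where
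$\delta\le\frac54\,2^{-j}$, vanishes where $\delta\ge\frac74\,2^{-j}$, and
satisfies $|\nabla^i\psi_j|\le C2^{ij}$ for $i\le m$.

\begin{lemma}\label{L:test}
Assume \eqref{critical}. For every finitely supported real sequence
$(a_j)$,
\begin{equation}\label{testnorm}
\Big\|\nabla^m\Big(x_n^k\sum_ja_j\psi_j\Big)\Big\|_p^p\le C\sum_j|a_j|^p .
\end{equation}
In particular, for $N\in\N$, the function
$u_N=x_n^k\sum_{j=1}^N(\psi_j-\psi_{j+N})$ belongs to
$C_c^\infty(\Omega_k)$ and satisfies
\begin{equation}\label{uN}
\|\nabla^mu_N\|_p^p\le CN,\qquad
|u_N(z\pm2^{-j}e)|=j2^{-jk}\quad\text{for }z\in K,\ 1\le j\le N .
\end{equation}
If $k$ is even, then $u_N\ge0$.
\end{lemma}

\begin{proof}
In the Leibniz formula for $\nabla^m(x_n^k\psi_j)$, the extreme term
$\psi_j\nabla^m(x_n^k)$ is zero. The other terms vanish outside the set
$\{2^{-j}<\delta<2^{1-j}\}$. Since $|x_n|\le\delta(x)$, they are bounded by
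$C2^{j(m-k)}$. These sets are disjoint and have measure at most
$C2^{-j(m-k)p}$. This gives \eqref{testnorm}.

Each difference $\psi_j-\psi_{j+N}$ is nonnegative and vanishes near $K$.
At $z\pm2^{-j}e$ we have $\delta=2^{-j}$, so that $\psi_l=1$ for $l\le j$
and $\psi_l=0$ for $l>j$. The remaining assertions follow.
\end{proof}

The next lemma is a converse. Up to an error in $\ell^p$, the values of
any test function above and below $K$ are given by a discrete Hardy
operator.

\begin{lemma}\label{L:trace}
Assume \eqref{critical} with $k\ge1$, and let $v\in C_c^\infty(\Omega_k)$.
Then there are continuous functions $\alpha_j,\beta_j^+,\beta_j^-$ on $K$,
$j\ge1$, such that
\begin{equation}\label{expansion}
2^{jk}v(z\pm2^{-j}e)=(\pm1)^k\sum_{l=1}^j\alpha_l(z)+\beta_j^\pm(z)
\quad\text{for }z\in K,
\end{equation}
and the function
$\Lambda=\sum_{j\ge1}(|\alpha_j|^p+|\beta_j^+|^p+|\beta_j^-|^p)$ satisfies
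\begin{equation}\label{Lambda}
\int_K\Lambda\,d\nu\le C\|\nabla^mv\|_p^p .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=|\nabla^mv|$ and $\theta=\frac{p-1}2$. Denote by $\|\cdot\|_\nu$ the
norm of $L^p(K,\nu)$ in the variable $z$. For $j\ge-2$, define $b_j\ge0$
by
\[
b_j^p=\int_{\{|y_n|<2^{-j}\}}f(y)^p\,(2^j|y_n|)^\theta\,dy .
\]
Summing a geometric series, we get $\sum_jb_j^p\le C\|f\|_p^p$.

Fix $j\ge-2$, and let $R=2^{-j}$, $|t|\le R$ and $\rho>0$. Set
$E(z,\rho)=B(z+te,\rho)\cap\{|y_n|<R\}$. The integral of $|y_n|^{-1/2}$
over any ball of radius $\rho$ is at most $C\rho^{n-1/2}$. Hence, by
H\"older's inequality,
\[
\Big(\int_{E(z,\rho)}f\,dy\Big)^p
\le C\rho^{n(p-1)-\theta}\int_{E(z,\rho)}f^p|y_n|^\theta\,dy .
\]
We integrate with respect to $\nu$, and use Fubini's theorem and
\eqref{regular}. Since $\kappa=(m-k)p$, the result is
\begin{equation}\label{average}
\Big\|\int_{E(z,\rho)}f\,dy\Big\|_\nu
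\le C\rho^{n-m+k}(R/\rho)^{\theta/p}\,b_j .
\end{equation}

Let $0\le i\le k-1$. Apply \eqref{sobolev} on $B(z,R)$ at the point $z+te$,
and split the integral into dyadic annuli about this point, with outer
radii $\rho_l=2^{1-l}R$, $l\ge0$. By \eqref{average},
\begin{equation}\label{remainder}
\big\|\nabla^i(v-\Pi_{B(z,R)}v)(z+te)\big\|_\nu
\le Cb_j\sum_{l\ge0}\rho_l^{k-i}(R/\rho_l)^{\theta/p}\le CR^{k-i}b_j .
\end{equation}
The series converges because $k-i\ge1>\theta/p$.

Write $\Pi_{B(z,R)}v(z+te)=\sum_{i=0}^{m-1}c_{j,i}(z)t^i$. Since $v$
vanishes near $K$, estimate \eqref{remainder} with $t=0$ gives
$\|c_{j,i}\|_\nu\le CR^{k-i}b_j$ for $i\le k-1$. Together with the case
$i=0$ of \eqref{remainder}, this yields
\begin{equation}\label{approx}
\Big\|v(z+te)-\sum_{i=k}^{m-1}c_{j,i}(z)t^i\Big\|_\nu\le C2^{-jk}b_j
\quad\text{for }|t|\le2^{-j}.
\end{equation}
Subtract the expressions in \eqref{approx} for $j$ and $j-1$, and recover
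the coefficients by Lagrange interpolation at $m$ equally spaced points
of $[0,2^{-j}]$. We find
\[
\|c_{j,i}-c_{j-1,i}\|_\nu\le C2^{j(i-k)}(b_j+b_{j-1}),
\qquad k\le i\le m-1,\quad j\ge-1 .
\]
As $v(z+te)=0$ for $3\le t\le4$, interpolation on $[3,4]$ likewise gives
$\|c_{-2,i}\|_\nu\le Cb_{-2}$.

Set $\alpha_1=c_{1,k}$, and $\alpha_j=c_{j,k}-c_{j-1,k}$ for $j\ge2$. The
last two estimates show that $\sum_j\|\alpha_j\|_\nu^p\le C\sum_jb_j^p$.
Define $\beta_j^\pm$ by \eqref{expansion}. By \eqref{approx} and the same
two estimates,
\[
\|\beta_j^\pm\|_\nu\le Cb_j+\sum_{i=k+1}^{m-1}2^{-j(i-k)}\|c_{j,i}\|_\nu
\le C\sum_{l=-2}^j2^{l-j}b_l .
\]
Young's inequality for sequences now gives \eqref{Lambda}.
\end{proof}

\begin{lemma}\label{L:counter}
Assume \eqref{critical} with $k\ge1$.
\begin{itemize}
\item[(a)] There is a measure $\mu$ on $\Omega_k$ satisfying
\eqref{isocap} such that $\int|u_N|^p\,d\mu\ge cN^2$ for every $N$.
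Consequently, both \eqref{trace} and \eqref{strong} fail along the
sequence $(u_N)$.
\item[(b)] If $k$ is odd, then \eqref{weak} fails on $\Omega_k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\lambda_j=2^{jkp}j^{1-p}$, and define
\[
\mu_0(E)=\sum_{j\ge1}\lambda_j\,\nu(\{z\in K:z+2^{-j}e\in E\}).
\]
For $l\le j$ we have $\lambda_l/\lambda_j\le2^{l-j}(1+j-l)^{p-1}$, and hence
$\sum_{l\le j}\lambda_l\le C\lambda_j$.

Let $F\subset\Omega_k$ be compact, and let $v\in C_c^\infty(\Omega_k)$
satisfy $v\ge1$ on $F$. Fix $z\in K$. Only finitely many of the points
$z+2^{-j}e$ lie in $F$. If there are any, let $j$ be the largest such
index. By \eqref{expansion} and H\"older's inequality,
$2^{jkp}\le(j+1)^{p-1}\Lambda(z)$. Therefore
\[
\sum_{l\ge1}\lambda_l\,\chi_F(z+2^{-l}e)\le C\lambda_j\le C\Lambda(z).
\]
Integrating in $z$ and using \eqref{Lambda}, we obtain
$\mu_0(F)\le C\cp(F,\Omega_k)$. Thus $\mu=c\mu_0$ satisfies
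\eqref{isocap} for a suitable $c$. By \eqref{uN},
\[
\int_0^\infty\cp(\{|u_N|\ge t\},\Omega_k)\,d(t^p)
\ge\int|u_N|^p\,d\mu\ge c\sum_{j=1}^N\lambda_jj^p2^{-jkp}
=c\sum_{j=1}^Nj ,
\]
whereas $\|\nabla^mu_N\|_p^p\le CN$.

(b) Let $F=(K+2^{-N}e)\cup(K-2^{-N}e)$, and let $v\in C_c^\infty(\Omega_k)$
satisfy $v\ge1$ on $F$. Add the two identities \eqref{expansion} with
$j=N$. Since $k$ is odd, the sums cancel, and
$2^{Nk+1}\le\beta_N^++\beta_N^-$ on $K$. By \eqref{Lambda},
$\cp(F,\Omega_k)\ge c2^{Nkp}$. For $t=N2^{-Nk}$ we have
$F\subset\{|u_N|\ge t\}$, and so
\[
t^p\cp(\{|u_N|\ge t\},\Omega_k)\ge cN^p .
\]
Since $p>1$, this is incompatible with \eqref{weak} and \eqref{uN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:given}]
Inequality \eqref{withhardy} follows from Lemmas \ref{L:majorant} and
\ref{L:truncation}, because $\{|u|\ge t\}\subset\{V\ge t\}$. Hence (i)
implies (ii). The identity
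$\int|u|^p\,d\mu=\int_0^\infty\mu(\{|u|\ge t\})\,d(t^p)$ shows that (ii)
implies (iii).

Assume now that $mp>n$, and that (iii) holds with a constant $C_0$. We
shall prove (i). Fix $r\in(1,p)$ with $mr>n$. Given $\ve>0$, let $\omega$
be the finite measure $d^{-mp}\chi_{\{d>\ve\}}\,dx$ on $\Omega$, and let
$\|\cdot\|_\omega$ be the norm of $L^p(\omega)$.

\emph{Step 1: expansion along segments.}
Almost every $x\in\Omega$ has a unique nearest point
$z(x)=x-d(x)\nabla d(x)$ on $\partial\Omega$, and $z$ is a Borel map on a
Borel set of full measure. Put $\gamma_s(x)=z(x)+s(x-z(x))$. This point
lies in $\Omega$ for $0<s\le1$.

For $u\in C_c^\infty(\Omega)$, let $\sum_{h=1}^{m-1}T_hu(x)s^h$ be the
polynomial that agrees with $u(\gamma_s(x))$ at
$s=0,\frac1{m-1},\dots,1$. It has no constant term because $u(z(x))=0$.
The choice $s=1$ gives
\begin{equation}\label{sumT}
u=\sum_{h=1}^{m-1}T_hu .
\end{equation}
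Interpolation reproduces polynomials of degree less than $m$. Thus
Lemma~\ref{L:boundary}, with $k=1$ and $B=B(z(x),d(x))$, implies
\begin{equation}\label{ray}
\Big|u(\gamma_s(x))-\sum_{h=1}^{m-1}T_hu(x)s^h\Big|\le Cd(x)^m\MM u(x),
\qquad0\le s\le1 .
\end{equation}
By \eqref{maximal}, the norm of the right-hand side in $L^p(\omega)$ is at
most $C\|\nabla^mu\|_p$. Define
\[
A_h=\sup\{\|T_hu\|_\omega:\ u\in C_c^\infty(\Omega),\
\|\nabla^mu\|_p\le1\}.
\]
These numbers are finite, since $|T_hu|\le C\max|u|$, $mp>n$, and $\omega$
is finite. We have to bound them independently of $\ve$.

\emph{Step 2: a dominant degree.}
Let $L\in\N$, to be chosen below. For each $i\in\{1,\dots,(m-1)L\}$, pick
an index $h$ that maximizes $2^{-ih}A_h$. Some index $k\in\{1,\dots,m-1\}$
is picked for all $i$ in a set $J$ with $L$ elements. Thus
\begin{equation}\label{dominant}
2^{i(k-h)}A_h\le A_k\quad\text{for }i\in J,\ 1\le h\le m-1 .
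\end{equation}
If $h\ne k$, the factors $2^{i(k-h)}$ are distinct powers of $2$, so
$\sum_{i\in J}2^{i(k-h)}A_h\le2A_k$. Set
\[
S_iu=2^{ik}\,u\circ\gamma_{2^{-i}},\qquad Du=\sum_{i\in J}|S_iu-T_ku| .
\]
Then \eqref{ray} gives $\|Du\|_\omega\le(2mA_k+C_L)\|\nabla^mu\|_p$, where
$C_L>0$ depends only on $m,n,p,L$. Hence
\begin{equation}\label{Dbound}
\|T_ku\|_\omega+\|Du\|_\omega\le b\,\|\nabla^mu\|_p,
\qquad\text{where }b=(2m+1)A_k+C_L .
\end{equation}

\emph{Step 3: absorption.}
Define a measure on $\Omega$ by
\[
\mu(E)=\sum_{i\in J}2^{ikp}\,\omega(\{x:\gamma_{2^{-i}}(x)\in E\}).
\]
Let $v\in C_c^\infty(\Omega)$ satisfy $v\ge1$ on a compact set $F$. Since
$k\ge1$, the sum below is at most twice its largest term, and so
\[
\sum_{i\in J}2^{ikp}\chi_F(\gamma_{2^{-i}}(x))
\le2\max_{i\in J}|S_iv(x)|^p\le2\big(|T_kv(x)|+Dv(x)\big)^p .
\]
By \eqref{Dbound}, $\mu(F)\le2b^p\cp(F,\Omega)$. Assumption (iii) therefore
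yields
\[
\int_\Omega\sum_{i\in J}|S_iu|^p\,d\omega=\int_\Omega|u|^p\,d\mu
\le2C_0b^p\|\nabla^mu\|_p^p
\]
for every $u\in C_c^\infty(\Omega)$. On the other hand,
\[
L^{1/p}|T_ku|\le\Big(\sum_{i\in J}|S_iu|^p\Big)^{1/p}+Du .
\]
Taking norms in $L^p(\omega)$ and then the supremum over $u$, we arrive at
\[
L^{1/p}A_k\le\big(1+(2C_0)^{1/p}\big)\big((2m+1)A_k+C_L\big).
\]
Choose $L$ with $L^{1/p}\ge(2m+2)(1+(2C_0)^{1/p})$. Since $A_k$ is finite,
it follows that $A_k\le C_L$. By \eqref{dominant},
$A_h\le2^{m^2L}C_L$ for every $h$. This bound does not depend on $\ve$.
We now use \eqref{sumT} and let $\ve\to0$ to obtain \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:all} and Corollary \ref{C:trace}]
If $p>n$, then Lemma~\ref{L:hardy} and \eqref{withhardy} give
\eqref{strong}, and hence \eqref{isocap} implies \eqref{trace}. If
$p\le n$, then $k=m-1$ satisfies \eqref{critical}, and
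Lemma~\ref{L:counter}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:positive}]
The case $m=2$ is due to Maz'ya \cite{Ma73}, and we recall his argument.
Let $u\ge0$ and $\ve>0$. Integration by parts gives
\[
\int\frac{|\partial_iu|^{2p}}{(u+\ve)^p}\,dx
=\frac{2p-1}{p-1}\int\frac{|\partial_iu|^{2p-2}\,\partial_i^2u}
{(u+\ve)^{p-1}}\,dx .
\]
By H\"older's inequality, the left-hand side is at most
$C\|\partial_i^2u\|_p^p$. Letting $\ve\to0$, we see that the function
$G=(|\nabla^2u|+|\nabla u|^2/u)\chi_{\{u>0\}}$ satisfies
$\|G\|_p\le C\|\nabla^2u\|_p$. Lemma~\ref{L:truncation} then applies with
$V=u$.

In the other two cases of \eqref{rangepos}, the assertion follows from
Lemma~\ref{L:hardy} and \eqref{withhardy}.

Suppose that none of the conditions \eqref{rangepos} holds. If $m$ is odd,
then $p\le n$, and we take $k=m-1$. If $m$ is even, then $m\ge4$ and
$2p\le n$, and we take $k=m-2$. In both cases $k$ is even, $k\ge2$, and
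\eqref{critical} holds. The functions $u_N$ are therefore nonnegative,
and Lemma~\ref{L:counter}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cone}]
(i)$\Rightarrow$(ii)\quad Assume first that $m$ is odd and $p>\frac n2$.
Let $k=m-1$, fix $r\in(\frac n2,p)$, and let $u\in C_c^\infty(\Omega)$.

For Whitney cubes, write $Q'\sim Q$ if $(Q')^*$ meets $Q$. Let $z_Q$ be a
point of $\partial\Omega$ nearest to $Q$. Put $B_Q=B(z_Q,a\ell_Q)$, where
$a=a(n)$ is so large that $Q^*\subset B_{Q'}$ whenever $Q'\sim Q$. Set
\[
\ve_Q=\Big(\frac1{|B_Q|}\int_{B_Q}|\nabla^mu|^r\,dy\Big)^{1/r}.
\]
Lemma~\ref{L:boundary} provides homogeneous polynomials $H_Q$ of degree
$k$, and a constant $C_1=C_1(m,n,p)$, such that
\begin{equation}\label{HQ}
|u(x)-H_Q(x-z_Q)|\le C_1\ell_Q^m\ve_Q\quad\text{for }x\in B_Q .
\end{equation}
With the map of Lemma~\ref{L:modulus}, define
\[
P_Q(x)=H_Q^\sharp(x-z_Q)+C_1\ell_Q^m\ve_Q,\qquad v=\sum_Q\eta_QP_Q .
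\]
If $\ell_Q$ is small enough, then $u=0$ on $B_Q$. In that case $\ve_Q=0$,
$H_Q=0$ by \eqref{HQ}, and $P_Q=0$. As $\Omega$ is bounded, the sum is
finite and $v\in C_c^\infty(\Omega)$. By \eqref{HQ} and
Lemma~\ref{L:modulus}(a), $P_Q\ge|u|$ on $Q^*$. Hence $v\ge|u|$.

To estimate $\nabla^mv$, let $Q'\sim Q$, and put $\ell=\ell_Q$,
$\ve=\ve_Q+\ve_{Q'}$ and $w=z_Q-z_{Q'}$. Note that
$\ell_{Q'}\approx\ell$ and $|w|\le C\ell$. By \eqref{HQ}, the polynomial
$H_Q(y)-H_{Q'}(y+w)$ is bounded by $C\ell^m\ve$ on the cube $Q-z_Q$. This
cube has side $\ell$ and lies within distance $C\ell$ of the origin. The
homogeneous parts of this polynomial of degrees $k$ and $k-1$ are
$H_Q-H_{Q'}$ and $-\partial_wH_{Q'}$. By scaling and the equivalence of
norms on polynomials of degree at most $k$,
\[
\|H_Q-H_{Q'}\|\le C\ell\ve,\qquad\|\partial_wH_{Q'}\|\le C\ell^2\ve .
\]
Parts (b) and (c) of Lemma~\ref{L:modulus} give the same bounds for
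$H_Q^\sharp-H_{Q'}^\sharp$ and $\partial_wH_{Q'}^\sharp$. Since
\[
H_Q^\sharp(y)-H_{Q'}^\sharp(y+w)=(H_Q^\sharp-H_{Q'}^\sharp)(y)
-\int_0^1\partial_wH_{Q'}^\sharp(y+sw)\,ds,
\]
we get $|P_Q-P_{Q'}|\le C\ell^m\ve$ on $Q$. This difference is a
polynomial of degree less than $m$, so
\[
|\nabla^i(P_Q-P_{Q'})|\le C\ell^{m-i}\ve\quad\text{on }Q,\qquad0\le i\le m .
\]
On $Q$ we have $v=P_Q+\sum_{Q'\sim Q}\eta_{Q'}(P_{Q'}-P_Q)$ and
$\nabla^mP_Q=0$. The Leibniz formula thus gives
\[
|\nabla^mv(x)|\le C\sum_{Q'\sim Q}\ve_{Q'}\le C\MM u(x)
\quad\text{for }x\in Q,
\]
and (ii) follows from \eqref{maximal}.

If $m$ is even and $p>n$, fix $r\in(n,p)$. By Lemma~\ref{L:boundary} with
$k=m$, estimate \eqref{HQ} holds with $H_Q=0$. The argument above then
applies with the constants $P_Q=C_1\ell_Q^m\ve_Q$.

(ii)$\Rightarrow$(iii)\quad Write $u\in W^{m,p}_0(\Omega)$ as $\sum_lu_l$,
with $u_l\in C_c^\infty(\Omega)$ and $\sum_l\|\nabla^mu_l\|_p<\infty$. Let
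$v_l$ be the majorants given by (ii). Then $v=\sum_lv_l$ belongs to
$W^{m,p}_0(\Omega)$ and $v\ge|u|$ a.e. Hence $u=v-(v-u)$ is a
decomposition of the required kind.

(iii)$\Rightarrow$(iv)\quad Let $v_1,v_2\in C_c^\infty(\Omega)$ be
admissible for $\cp(F_1,\Omega)$ and $\cp(F_2,\Omega)$. By the
Krein--\v Smulian theorem, there is $w\in W^{m,p}_0(\Omega)$ such that
\[
w\ge|v_1|+|v_2|\ \text{ a.e.},\qquad
\|\nabla^mw\|_p\le C_\Omega\big(\|\nabla^mv_1\|_p+\|\nabla^mv_2\|_p\big),
\]
with $C_\Omega$ independent of $v_1$ and $v_2$. Choose
$w_l\in C_c^\infty(\Omega)$ converging to $w$, a sequence of nonnegative
mollifiers $\varrho_l$, and $\zeta\in C_c^\infty(\Omega)$ equal to $1$ on
$F_1\cup F_2$. The functions
\[
\zeta\,(\varrho_l*w)+(1-\zeta)w_l
\]
belong to $C_c^\infty(\Omega)$ and converge to $w$ in $W^{m,p}(\rn)$. On
$F_1\cup F_2$ they are at least $\varrho_l*(|v_1|+|v_2|)$, which exceeds
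$\frac12$ there for large $l$. Thus
$\cp(F_1\cup F_2,\Omega)\le2^p\|\nabla^mw\|_p^p$, and (iv) follows.

(iv)$\Rightarrow$(v)\quad Apply (iv) to $\{u\ge t\}$ and $\{-u\ge t\}$, for
which $u/t$ and $-u/t$ are admissible.

(v)$\Rightarrow$(i)\quad Suppose that (i) fails. If $m$ is even, then
$p\le n$, and we take $k=m-1$. If $m$ is odd, then $2p\le n$, and we take
$k=m-2$. In both cases $k$ is odd and positive, and \eqref{critical}
holds. By Lemma~\ref{L:counter}(b), statement (v) fails.
\end{proof}

\begin{proof}[Proof of the assertion in Remark \ref{R:sharp}]
Let $mp\le n$, so that \eqref{critical} holds with $k=0$. Put $B=B(0,2)$
and $\phi_N=\frac1N\sum_{j=N+1}^{2N}\psi_j$. The function $\phi_N$ equals
$1$ near $K$, and its support shrinks to $K$ as $N\to\infty$. By
\eqref{testnorm}, $\phi_N\to0$ in $W^{m,p}_0(B)$. Multiplying test
functions by $1-\phi_N$, we see that $\cp(F,\Omega_0)=\cp(F,B)$ for every
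compact $F\subset\Omega_0$. The ball supports \eqref{hardy}, and hence
\eqref{strong}. So \eqref{strong} holds on $\Omega_0$ as well.

If \eqref{hardy} held on $\Omega_0$, we could apply it to
$(1-\phi_N)\psi_1$. Since $d\le\delta$, $\kappa=mp$ and $|K|=0$, Fatou's
lemma would show that $\delta^{-\kappa}$ is integrable near $K$. This
would force $\rho^{-\kappa}|\{\delta\le\rho\}|\to0$ as $\rho\to0$, which
contradicts \eqref{regular}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} D.~R.~Adams, \textit{On the existence of capacitary strong
type estimates in $\rn$}, Ark. Mat. \textbf{14} (1976), 125--140.

\bibitem{AH} D.~R.~Adams and L.~I.~Hedberg, \textit{Function spaces and
potential theory}, Springer, Berlin, 1996.

\bibitem{AT} C.~D.~Aliprantis and R.~Tourky, \textit{Cones and duality},
Amer. Math. Soc., Providence, 2007.

\bibitem{An} A.~Ancona, \textit{Une propri\'et\'e des espaces de Sobolev},
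C. R. Acad. Sci. Paris S\'er. I Math. \textbf{292} (1981), 477--480.

\bibitem{AY} H.~Araki and S.~Yamagami, \textit{An inequality for
Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem{BS} S.~C.~Brenner and L.~R.~Scott, \textit{The mathematical theory
of finite element methods}, 3rd ed., Springer, New York, 2008.

\bibitem{CPS} A.~Cianchi, L.~Pick and L.~Slav\'ikov\'a, \textit{Banach
algebras of weakly differentiable functions}, arXiv preprint, December
2015.

\bibitem{Da} B.~E.~J.~Dahlberg, \textit{Regularity properties of Riesz
potentials}, Indiana Univ. Math. J. \textbf{28} (1979), 257--268.

\bibitem{Haj} P.~Haj\l asz, \textit{Pointwise Hardy inequalities}, Proc.
Amer. Math. Soc. \textbf{127} (1999), 417--423.

\bibitem{Han} K.~Hansson, \textit{Imbedding theorems of Sobolev type in
potential theory}, Math. Scand. \textbf{45} (1979), 77--102.

\bibitem{He} L.~I.~Hedberg, \textit{On certain convolution inequalities},
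Proc. Amer. Math. Soc. \textbf{36} (1972), 505--510.

\bibitem{Le} J.~L.~Lewis, \textit{Uniformly fat sets}, Trans. Amer. Math.
Soc. \textbf{308} (1988), 177--196.

\bibitem{Ma73} V.~G.~Maz'ya, \textit{On certain integral inequalities for
functions of many variables}, J. Soviet Math. \textbf{1} (1973), 205--234.

\bibitem{Mabook} V.~G.~Maz'ya, \textit{Sobolev spaces with applications to
elliptic partial differential equations}, Springer, Heidelberg, 2011.

\bibitem{Ma18} V.~G.~Maz'ya, \textit{Seventy five (thousand) unsolved
problems in analysis and partial differential equations}, Integral
Equations Operator Theory \textbf{90} (2018), Paper No.~25.

\bibitem{St} E.~M.~Stein, \textit{Singular integrals and differentiability
properties of functions}, Princeton Univ. Press, Princeton, 1970.

\bibitem{Wa90} A.~Wannebo, \textit{Hardy inequalities}, Proc. Amer. Math.
Soc. \textbf{109} (1990), 85--95.

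\bibitem{Wa04} A.~Wannebo, \textit{Hardy and Hardy PDO type inequalities in
domains. Part I}, arXiv preprint, 2004.

\end{thebibliography}

\end{document}
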